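\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\fakesection}[1]{\par\refstepcounter{section}\sectionmark{#1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\la}{\lambda}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ta}{\tilde\alpha}
\renewcommand{\d}{\partial}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{quoted}{{\sc Theorem}}
\renewcommand{\thequoted}{\Alph{quoted}}
\newenvironment{defn}{\medskip\noindent{\it Definition:\/} }{\medskip}

\title[The quantum Birkhoff conjecture]{Bohr--Sommerfeld spectra and the quantum Birkhoff conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

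\begin{document}

\begin{abstract}
We prove a spectral form of the quantum Birkhoff conjecture. If almost all Dirichlet (or Neumann) eigenvalues of a smooth strictly convex plane domain are given by tame Bohr--Sommerfeld rules, then its billiard is integrable near the boundary. By the recent solution of the classical conjecture, the domain is then an ellipse. The rules need not be related in any way to the domain. In particular, ellipses of every eccentricity are spectrally determined among smooth strictly convex domains.
\end{abstract}

\maketitle

\fakesection{Introduction}

This article is concerned with the question whether one can hear that a billiard table is integrable. The frequencies of an ellipse are labelled by two integers, on which they depend through a Bohr--Sommerfeld rule. Hezari and Zelditch \cite{HZ20} used this structure to reprove the infinitesimal spectral rigidity of the ellipse. They also proposed a quantum Birkhoff conjecture, that no other table is quantum integrable, and observed that it admits several formulations. We prove a formulation in which the hypothesis concerns the eigenvalues alone. No commuting operator, separation of variables or first integral is assumed.

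Throughout, $\Omega\subset\R^2$ is a bounded \emph{strictly convex} domain, meaning that $\d\Omega$ is $C^\infty$ and has positive curvature. Its Dirichlet (or Neumann) eigenvalues are $\la_1^2\le\la_2^2\le\cdots$, and $T$ is its billiard map on $B^*\d\Omega$.

\begin{defn}
A \emph{Bohr--Sommerfeld rule} is a real classical symbol $g\sim G+g_0+g_{-1}+\cdots$ of order one on an open sector $\mathcal C\subset\R^2$, such that $G>0$ and the curve $\{G=1\}$ has non-vanishing curvature. The expansion is required to be uniform only on closed subsectors. The rule is \emph{tame} if $G$ is definable in an o-minimal expansion of the real field.

The spectrum of $\Omega$ is \emph{integrable} if there are finitely many tame rules $(\mathcal C_i,g^i)$ with the following property. For each $\delta>0$ there are closed subsectors $\mathcal K_i\subset\mathcal C_i$ such that, for every $M$, the set of $j$ with
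\begin{equation}\label{EXC}
\operatorname{dist}\Big(\la_j,\ \bigcup_i g^i(\mathcal K_i\cap\Z^2)\Big)>\la_j^{-M}
\end{equation}
has upper density at most $\delta$.
\end{defn}

Maslov indices are absorbed in the lower order terms, which are arbitrary. Nothing is required at the edges of the sectors, which in examples correspond to separatrices and other singular tori. Tameness limits the oscillation of $G$ at these edges. It holds when the action variables are integrals of globally subanalytic functions \cite{CLR,DM}, as they are for ellipses and flat tori.

\subsection{Statement of results}

\begin{theo}\label{MAIN}
A strictly convex domain has integrable Dirichlet (resp.\ Neumann) spectrum if and only if it is an ellipse.
\end{theo}

Discs count as ellipses. The work of this article is the passage from the spectrum to the dynamics:

\begin{theo}\label{COLLAR}
If $\Omega$ has integrable spectrum, then a one-sided neighborhood of the glancing circle in $B^*\d\Omega$ is continuously foliated by essential $T$-invariant curves.
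\end{theo}

To deduce Theorem \ref{MAIN} we quote the classical Birkhoff conjecture, from two recent preprints. They are not used in the proof of Theorem \ref{COLLAR}.

\begin{quoted}[OpenAI, {\cite[Theorem 1.1]{OA1}}, relying on \cite{OA2}]\label{BIRK}
Let $\Omega$ be strictly convex. Suppose that a $T$-invariant open annulus contains all points with sufficiently small positive angle of incidence, and is homeomorphic to $S^1\times(0,1)$ in such a way that each circle $S^1\times\{b\}$ is an essential invariant curve. Then $\Omega$ is an ellipse.
\end{quoted}

The proof of Theorem \ref{COLLAR} has two parts. Every family of KAM curves produces, through quasi-modes, a positive proportion of the eigenvalues, and these obey a Bohr--Sommerfeld rule of their own. In the first part we count integer points to show that this rule can share so many values with a given one only if their principal symbols are linearly equivalent, to infinite order, at some point. This bounds the Birkhoff invariants at a point of each KAM family (Proposition \ref{JETS}). In the second part we place a KAM family very close to a resonance. The resonance contributes a double pole to its normal form, and the coefficient of the pole is a sum of squares of resonant Fourier coefficients. The bound forces these coefficients to be so small that a Newton iteration converges on a whole annulus, with no frequencies excluded.

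\subsection{Spectral determination of ellipses}

\begin{cor}\label{HEAR}
Let $E$ be an ellipse of any eccentricity, and let $\Omega$ be strictly convex. Suppose that, after removal of a subsequence of density zero, the Dirichlet (resp.\ Neumann) spectrum of $\Omega$ is contained, with multiplicities, in that of $E$. Then $\Omega$ is an ellipse. If $\Omega$ and $E$ are isospectral, they are congruent.
\end{cor}

Removing a subsequence of density zero can change the singularities of the wave trace and all heat invariants except the area. Thus the usual trace invariants are not available under the first hypothesis, nor in Theorem \ref{MAIN}.

\subsection{Related results and open problems}

Hezari and Zelditch proved that ellipses are infinitesimally rigid under symmetric deformations \cite{HZ12,HZ20}, and that ellipses of small eccentricity are spectrally determined among all smooth domains \cite{HZ22}. Koval \cite{Ko} proved local spectral uniqueness for almost every ellipse. He also derived global length spectral rigidity from a strong form of the Birkhoff conjecture. Zhou \cite{Zh} showed that analyticity is audible among strictly convex domains. Results on the classical conjecture before Theorem \ref{BIRK} include \cite{ADK,KS,BM}.

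The closest antecedent of our method is the work of Popov and Topalov \cite{PT}, who obtain invariants of isospectral \emph{deformations} from KAM quasi-modes. There, continuity in the parameter matches the quasi-frequencies of different domains. Gomes and Hassell \cite{GH} control coincidences of quasi-frequencies by excluding values of a parameter. We have no parameter, and use instead the determinant method of Bombieri and Pila \cite{BP} and a theorem of Salberger \cite{Sa}, which builds on \cite{HB}. The use of information on a normal form to run a Newton scheme without excluding frequencies goes back to R\"ussmann \cite{Ru}; see also \cite{Kr}.

Two questions are not settled here. We do not show that a smooth domain isospectral to a very eccentric ellipse must be strictly convex. We also do not know whether tameness, which enters only through Lemma \ref{TAME}, can be omitted.

\section{Classical billiard dynamics}\label{CLASSICAL}

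We write $\T=\R/\Z$, and $\|\cdot\|_k$ for the $C^k$ norm.

\subsection{The billiard map near the boundary}

Let $L=|\d\Omega|$, and let $(s,\eta)$ be the usual coordinates on $B^*\d\Omega$. Take action-angle variables $(x,y)\in\T\times[0,y_*)$ for the interpolating Hamiltonian of Marvizi and Melrose \cite[Theorem 3.2]{MM}. Then $\eta\,ds=(L-y)\,dx+d\psi$ for some function $\psi$, the glancing circle is $\{y=0\}$, and
\[
T(x,y)=(x+\alpha_*'(y),\,y)+O(y^\infty),\qquad \alpha_*(y)=y^{3/2}B(y),
\]
where $B$ is smooth and $B(0)>0$. The error estimate holds with all derivatives.

The map $T$ is exact, since $T^*(\eta\,ds)-\eta\,ds=d\ell$, where $\ell$ is the chord length. Hence, for small $r>0$, the restriction of $T$ to $\T\times[r,5r]$ is the time one map of a Hamiltonian
\begin{equation}\label{KR}
K_r=\alpha_*(y)+f_r(x,t,y),\qquad t\in\T,\qquad \|f_r\|_k=O(r^\infty)\ \text{ for all }k.
\end{equation}
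To obtain it, write $T$ as the integrable map composed with an exact map close to the identity, and suspend the latter by a Hamiltonian supported in $0<t<1$. We add a constant to $K_r$ so that the integral of $(L-y)\,dx+K_r\,dt$ over an orbit segment $0\le t\le1$ equals $\ell-\psi\circ T+\psi$. This function and $(L-y)\alpha_*'+\alpha_*$ both vanish at $y=0$ and have the same differential modulo $O(y^\infty)$. So the constant is $O(r^\infty)$.

A \emph{change of variables} will mean an exact symplectic embedding in the extended phase space $(x,t,y,e)$ which is homotopic to the inclusion, preserves $t$, and transforms $e+K(x,t,y)$ into a function of the same form. An example is the time one flow $\Psi_w$ of a small function $w(x,t,y)$. Our sign conventions are
\[
\{e+\alpha(y),w\}=-\lcal w,\qquad \lcal=\d_t+\alpha'(y)\d_x,\qquad \{f,w\}=f_xw_y-f_yw_x.
\]

\subsection{KAM families}

\begin{defn}
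A \emph{KAM family} of $K$ is a pair $(\Lambda,\ta)$, where $\Lambda\subset\R$ is compact of positive measure, $\ta$ is smooth near $\Lambda$ with $\ta''>0$, the set $\ta'(\Lambda)$ satisfies a uniform Diophantine condition, and a smooth change of variables brings $K$ to $\ta(y)$ plus a function which is flat on $\T^2\times\Lambda$.
\end{defn}

From the differentiable KAM theorem we need only that the smallness threshold is polynomial in the data.

\begin{quoted}[\cite{Po,La,PT}]\label{KAM}
There are absolute constants $k_1\ge20$ and $C_1$ with the following property. Let $0<\varkappa<1/2$, and let $K=\alpha(y)+f(x,t,y)$ be smooth on $\T^2\times I$, with
\[
|I|\ge\varkappa,\qquad \alpha''\ge\varkappa,\qquad \|\alpha\|_{k_1}\le\varkappa^{-1},\qquad \|f\|_{k_1}\le\varkappa^{C_1}.
\]
Then $K$ has a KAM family with $\Lambda\subset I$ and $|\ta^{(j)}-\alpha^{(j)}|\le\varkappa$ on $\Lambda$ for $0\le j\le20$.
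\end{quoted}

Let $(\Lambda,\ta)$ be a KAM family of $K_r$. Each $y\in\Lambda$ gives an invariant torus of the unit speed billiard flow. By our normalization, the periods of the Liouville form on this torus are $L-y$ and $\ta(y)$. We call
\[
\gamma(y)=\tfrac1{2\pi}\big(L-y,\ \ta(y)\big)
\]
the \emph{action curve}. We let $H$ be the function, homogeneous of degree one, which equals $1$ on it. The family is \emph{admissible} if $\Lambda\subset[r,5r]$ and
\begin{equation}\label{ADM}
|\ta^{(j)}-\alpha_*^{(j)}|\le r^{100}\quad\text{on }\Lambda,\qquad 0\le j\le12 .
\end{equation}

\subsection{Linear invariants of action curves}

Let $\gamma(y)$ be any plane curve for which $D_1=\det(\gamma,\gamma')$ and $D_2=\det(\gamma',\gamma'')$ do not vanish. Its centro-affine arclength and curvature are
\[
d\sigma=|D_2/D_1|^{1/2}\,dy,\qquad \chi=\d_\sigma\log|D_2/D_1^3| .
\]
Up to a simultaneous change of sign, they are invariant under reparametrization and under $GL_2(\R)$. For an action curve, up to a common factor, $D_1=(L-y)\ta'+\ta$ and $D_2=-\ta''$. If the family is admissible, then on $\Lambda$, uniformly as $r\to0$,
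\begin{equation}\label{CHI}
\chi^2=\frac{8L}{y}\,(1+o(1)),\qquad \frac{\d_\sigma\chi}{\chi^2}=\frac14+o(1).
\end{equation}

\begin{lem}\label{TAME}
Let $G$ be the principal symbol of a tame rule. There is $C$ such that, at every point of $\{G=1\}$ where $|\chi|\ge C$ and $\frac18\le\d_\sigma\chi/\chi^2\le\frac12$, one has $|\d_\sigma^j\chi|\le C|\chi|^{j+1}$ for $j\le17$.
\end{lem}

\begin{proof}
The functions $\chi$ and $\d_\sigma\chi$ are definable. Let $W$ be the set where $\chi\neq0$ and $\frac18\le\d_\sigma\chi/\chi^2\le\frac12$. On $W$ the function $v=1/|\chi|$ satisfies $\frac18\le|\d_\sigma v|\le\frac12$. By the monotonicity theorem \cite{vdD}, for small $v_0$ the set $W\cap\{v<v_0\}$ is a finite union of arcs, each mapped diffeomorphically by $v$ onto $(0,v_0)$. On such an arc $\d_\sigma=F(v)\d_v$, with $F$ smooth, bounded and definable. The definable function $vF'(v)$ has a limit in $[-\infty,\infty]$ at $0$, and the limit is zero because $F$ is bounded. By induction each $(v\d_v)^jF$ is bounded near $0$. Hence $(F\d_v)^jv^{-1}=O(v^{-j-1})$.
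\end{proof}

The action curve is close to a cusp. The next lemma uses this to exclude algebraic relations of low degree.

\begin{lem}\label{CUSP}
The following holds for all small $r$. Let $(\Lambda,\ta)$ be admissible and let $p\in\gamma(\Lambda)$. Let $G$ be the principal symbol of any rule, and let $G(p')=1$. Then no non-zero polynomial $P(a,b)$ on $\R^2\times\R^2$ of degree at most $4$ has a restriction to the hypersurface $H(a)=G(b)$ which is flat at $(p,p')$.
\end{lem}

\begin{proof}
Suppose that such polynomials exist for a sequence $r\to0$. We work with formal power series at $(p,p')$, and let $\beta$ be a formal parametrization of $\{G=1\}$. The hypersurface is a cone, so we may take $P$ homogeneous and irreducible over $\C$. Then $P(\gamma,\beta)=0$. By homogeneity, $P(\cdot,\beta)$ is not identically zero. Hence the polynomials vanishing on $\gamma$ are the multiples of an irreducible polynomial $F(a)$ of degree at most $4$, and $F$ divides $P(\cdot,\beta)$.

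Use the affine coordinates
\[
Y=(L-2\pi a_1)/r,\qquad Z=2\pi a_2/(B(0)r^{3/2}).
\]
By \eqref{ADM}, along a subsequence the $12$-jet of $\gamma$ at $p$ converges to the $12$-jet of $Z=Y^{3/2}$ at a point with $1\le Y\le5$. After normalization, $F$ converges in these coordinates to a polynomial $F_\infty\ne0$. It meets the cubic $Z^2=Y^3$ with multiplicity at least $13$. By B\'ezout's theorem, $F_\infty$ is divisible by $Z^2-Y^3$.

Choose $Z_0$ with $F_\infty(\cdot,Z_0)\not\equiv0$, and let $a^0$ be the point $(Y,Z)=(0,Z_0)$. The line $\tau\mapsto\tau a^0$ is given by $Y=L(1-\tau)/r$, $Z=Z_0(1-rY/L)$. By Hurwitz's theorem, $F(\tau a^0)$ has three zeros $\tau_1,\tau_2,\tau_3=1+O(r)$, counted with multiplicity.

The polynomial $\Pi(\tau,b)=P(\tau a^0,b)$ is not zero. Otherwise $P$ would be a linear form in $a$, and $\gamma$ would be straight. By homogeneity, $\Pi$ has the three roots $\tau=\tau_iG(b)$. So the polynomials vanishing at $\tau=G(b)$ are the multiples of an irreducible homogeneous polynomial $\Xi(\tau,b)$ of degree at most $4$. Its degree is at least $2$, since $G$ is not linear, and $G$ is a simple root of it. At least two powers of $\tau$ occur in $\Xi$. Thus $\Xi(\tau/\tau_i,b)$ and $\Xi(\tau/\tau_j,b)$ are proportional only if $(\tau_i/\tau_j)^n=1$ for some $1\le n\le4$. For small $r$ this means $\tau_i=\tau_j$. Therefore $\prod_{i=1}^3\Xi(\tau/\tau_i,b)$ divides $\Pi$. This gives $\deg P\ge6$, a contradiction.
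\end{proof}

\section{Quantum billiards}

\subsection{Quasi-modes of a KAM family}

To a KAM family of $K_r$ are attached asymptotically orthonormal quasi-modes of arbitrarily high order, for either boundary condition. Their frequencies $\mu$ are given by quantization conditions
\[
\mu(L-y)=2\pi a_1,\qquad \mu\,\ta(y)+\sum_{j\ge0}\mu^{-j}q_j(y)=2\pi a_2,\qquad a\in\Z^2,
\]
with smooth $q_j$ and with $\operatorname{dist}(y,\Lambda)=O(1/\mu)$. Since $D_1\neq0$, these conditions define $\mu$ as a classical symbol in $a$. Asymptotic orthonormality assigns distinct eigenvalue indices to distinct $a$. We use the result in the following form.

\begin{quoted}[Lazutkin {\cite[Chapter VII]{La}}; see also \cite{CdV,PT}]\label{QM}
Let $(\Lambda,\ta)$ be a KAM family of $K_r$, and let $\mathcal A$ be the set of $a\in\Z^2$ within distance $1$ of the cone $\R_+\gamma(\Lambda)$. For each $M$ there are a real classical symbol $h$ with principal symbol $H$, and an injective map $a\mapsto j(a)$ defined for all large $a\in\mathcal A$, such that
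\[
\la_{j(a)}=h(a)+O(|a|^{-M}).
\]
\end{quoted}

Since $\Lambda$ has positive measure, the set $\mathcal A_\la$ of lattice points within distance $1$ of $[\la,2\la]\cdot\gamma(\Lambda)$ has at least $c\la^2$ elements. Here $c>0$ depends only on the family.

\subsection{The ellipse}

\begin{lem}\label{ELL}
Every ellipse has integrable spectrum.
\end{lem}

\begin{proof}
Separation of variables gives Bohr--Sommerfeld conditions to all orders for each parity, on each side of the separatrix. They are uniform on compact subintervals of the two open action intervals \cite{KR}, \cite[Section 3]{HZ20}. For a disc there is one interval, and one uses Debye's expansion of the Bessel functions. Solving the conditions for the frequency gives finitely many classical symbols.

The level curves of their principal symbols are parametrized by the radial and angular actions. These are integrals of semialgebraic functions, so they are definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{CLR,DM}. The curves are analytic, and they are not straight because the rotation number is not constant. They therefore have finitely many inflection points, and we cut the sectors along the corresponding rays.

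Distinct labels give orthogonal eigenfunctions. The tori belonging to large closed subsectors fill all but an arbitrarily small part of the Liouville measure. By Weyl's law, the remaining eigenvalues have arbitrarily small upper density.
\end{proof}

\section{Common values of two Bohr--Sommerfeld rules}

We need two results on integer points. In both, the constants depend only on the degree and on $\epsilon>0$.

\begin{quoted}\label{COUNT}
{\rm(i) (\cite{BP,Pi})} An irreducible curve of degree at least $2$ in affine $3$-space contains $O(\la^{1/2+\epsilon})$ integer points of size at most $\la$.

{\rm(ii) (\cite[Theorem 7.2]{Sa})} Consider a geometrically irreducible surface of degree $n$ in affine $3$-space, defined over $\Q$. All but $O(\la^{2/\sqrt n+\epsilon})$ of its integer points of size at most $\la$ lie on $O(\la^{1/\sqrt n+\epsilon})$ irreducible curves of degree $O(1)$.
\end{quoted}

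\begin{prop}\label{OVERLAP}
Let $H,G$ be principal symbols of rules, not necessarily tame. Let $X\subset\{H=1,\ a_1\ne0\}$ and $X'\subset\{G=1\}$ be compact. Assume that, for all $(p,p')\in X\times X'$,
\begin{enumerate}
\item[(a)] no non-zero polynomial of degree at most $4$ has a restriction to $\{H(a)=G(b)\}$ which is flat at $(p,p')$;
\item[(b)] there is no $\Theta\in GL_2(\R)$ such that $\Theta p=p'$ and $G\circ\Theta-H$ is flat at $p$.
\end{enumerate}
Then there is $M$ with the following property. Let $h,g$ be any real classical symbols with principal symbols $H,G$, and let $\la$ be a large integer. Then at most $O(\la^{1.97})$ points $a\in\Z^2$ within distance $1$ of $[\la,2\la]\cdot X$ satisfy
\[
|h(a)-g(b)|\le\la^{-M}\quad\text{for some } b\in\Z^2\cap\R_+X'.
\]
\end{prop}

\begin{proof}
Choose one $b$ for each such $a$. The points $(a,b)/\la$ lie within $O(1/\la)$ of the compact set $\mathcal Z=[1,2]\cdot(X\times X')$. We count them in the slices $a_1=\text{const}$, which have coordinates $(a_2,b_1,b_2)$.

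\medskip\noindent\textbf{Step 1: finite order of contact.}
Let $z\in\mathcal Z$, and let $\Sigma_z$ be the surface $H=G$ in the slice through $z$. It is smooth because $dG\ne0$. We claim that there is $k$, independent of $z$, such that
\begin{enumerate}
\item[(a$'$)] every non-zero polynomial in $(a_2,b)$ of degree at most $4$, restricted to $\Sigma_z$, vanishes at $z$ to order at most $k$;
\item[(b$'$)] on every line through $z$ in the slice, $H-G$ vanishes at $z$ to order at most $k$.
\end{enumerate}
By compactness and semicontinuity of the order, it suffices to exclude infinite order. By homogeneity we may take $z=(p,p')$. For (a$'$), homogenize the polynomial by means of $a_1$ and use (a). For (b$'$), let $(\xi,\xi')\in\R^2\times\R^2$ be the direction of the line, so that $\xi_1=0$. If $\xi=0$, infinite order contradicts the curvature condition on $G$. If $\xi\ne0$, then $p,\xi$ is a basis. Define $\Theta p=p'$ and $\Theta\xi=\xi'$. By homogeneity $G\circ\Theta-H$ is flat at $p$. The curvature condition on $H$ makes $\Theta$ invertible, contrary to (b).

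The number $M$ will depend only on $k$.

\medskip\noindent\textbf{Step 2: patches.}
Put $\hbar=1/\la$, and truncate $h$ and $g$ with error $O(\la^{-M})$. Then
\[
\Phi(\hbar,a,b)=\hbar\big(h(a/\hbar)-g(b/\hbar)\big)
\]
is smooth up to $\hbar=0$, where it equals $H-G$. At our rescaled points, $\Phi=O(\la^{-M})$. Cover $\mathcal Z$ by finitely many charts in which the slices of $\{\Phi=0\}$ are parametrized by $u=(u_1,u_2)$, smoothly in $\hbar$ and in the slice. Divide the $u$-plane into squares of side $\rho=\la^{-1/100}$. This divides our points into $O(\la^{1.02})$ sets $S$, one for each slice, chart and square. It suffices to prove that $\#S=O(\la^{0.95})$, uniformly.

A line contains at most $k$ points of $S$. Indeed, by (b$'$) some derivative of $\Phi$ along the line, of order $j\le k$, is bounded away from zero on the patch. The rescaled points are $1/\la$-separated. If there were $j+1$ of them, the divided difference of $\Phi$ would be $O(\la^{j-M})$. This is impossible if $M>k$.

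By Theorem \ref{COUNT}(i), it follows that
\begin{equation}\label{CURVE}
\text{a curve of bounded degree contains $O(\la^{1/2+\epsilon})$ points of $S$.}
\end{equation}

\medskip\noindent\textbf{Step 3: an auxiliary surface.}
We use the following form of the argument of \cite{BP}. Consider the $n$ monomials of degree at most $D$ in some of the coordinates $(a_2,b_1,b_2)/\la$. Suppose that on a set $S'\subset S$ each of them is, up to $O(\rho^N)$, a bounded linear combination of boundedly many functions $\phi_i=O(\rho^{e_i})$, where $0\le e_1\le e_2\le\cdots$. The determinant of the monomials at any $n$ points of $S'$ is then $O(\rho^{e_1+\dots+e_n}+\rho^N)$. It is also an integer multiple of $\la^{-nD}$. If
\begin{equation}\label{DET}
e_1+\dots+e_n>100\,nD\quad\text{and}\quad N>100\,nD,
\end{equation}
all these determinants vanish for large $\la$. Then a non-zero polynomial of degree at most $D$ with rational coefficients vanishes on $S'$.

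Apply this to $S$ and all three coordinates. Expand the monomials in Taylor series in $u$ about the center $u^0$ of the square, so that the $\phi_i$ are the monomials in $u-u^0$. Here $n\asymp D^3$ and $e_1+\dots+e_n\asymp n^{3/2}$. So \eqref{DET} holds for an absolute $D$ and a large $N$, provided that $M\ge N$. Thus $S$ lies on boundedly many surfaces $P=0$ of bounded degree, with $P$ irreducible over $\Q$.

If $P$ is reducible over $\C$, its rational zeros lie on the intersection of two conjugate components, and \eqref{CURVE} applies. If $P$ is irreducible over $\C$ of degree at least $5$, then Theorem \ref{COUNT}(ii) and \eqref{CURVE} bound the number of its zeros in $S$ by
\[
O\big(\la^{2/\sqrt5+\epsilon}+\la^{1/\sqrt5+1/2+2\epsilon}\big)=O(\la^{0.95}).
\]

\medskip\noindent\textbf{Step 4: surfaces of degree at most four.}
Let $\deg P\le4$ and $S'=S\cap\{P=0\}$. Normalize $P$ to have norm one as a polynomial in the rescaled coordinates. Its restriction to the slice of $\{\Phi=0\}$ is a smooth function $\tilde P$ of $u$ and of parameters, namely $\hbar$, the slice and the coefficients of $P$. On $S'$ we have $\tilde P=O(\la^{-M})$.

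Fix a point of $\mathcal Z$, a normalized $P$, and $\hbar=0$. If $\tilde P\neq0$ there, then $S'$ is empty for nearby data. Otherwise, by (a$'$) and a linear change of $u$, the function $\tilde P$ vanishes there to order at most $k$ in $u_2$. Apply the Malgrange division theorem in $u$ and the parameters jointly. For nearby data, each of finitely many given monomials is a smooth multiple of $\tilde P$ plus $\sum_{j<k}c_j(u_1)u_2^j$, with $c_j$ smooth in $u_1$ and the parameters. By compactness, finitely many such neighborhoods suffice.

We may therefore take for the $\phi_i$ the functions $(u_1-u_1^0)^lu_2^j$ with $j<k$. Then $e_i\ge i/k-1$. With two coordinates we have $n\asymp D^2$, so \eqref{DET} holds for $D,N,M$ large in terms of $k$. We obtain non-zero polynomials $P_1(a_2,b_1)$ and $P_2(a_2,b_2)$ of bounded degree vanishing on $S'$. Their common zero set is contained in boundedly many curves of bounded degree and planes $a_2=\text{const}$. Each such plane contains at most one point of $S$. By \eqref{CURVE}, $\#S'=O(\la^{1/2+\epsilon})$.
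\end{proof}

We can now state what the spectrum says about the dynamics.

\begin{prop}\label{JETS}
Suppose that $\Omega$ has integrable spectrum. There is $C$ such that, for all small $r$, every admissible KAM family of $K_r$ has a point $y\in\Lambda$ with
\[
|\ta^{(20)}(y)|\le r^{-C}.
\]
\end{prop}

\begin{proof}
We first show that, at some point of $X=\gamma(\Lambda)$, the action curve is linearly equivalent to infinite order to one of the curves $\{G^i=1\}$. Suppose not. Fix $\delta>0$, let $\mathcal K_i$ be the corresponding subsectors, and put $X'_i=\mathcal K_i\cap\{G^i=1\}$. Hypothesis (b) of Proposition \ref{OVERLAP} holds by assumption, and (a) holds by Lemma \ref{CUSP}. Take $M$ valid for all $i$, and take $h$ from Theorem \ref{QM} with exponent $M+1$.

For all but $O(\la^{1.97})$ points $a\in\mathcal A_\la$, the number $h(a)$ is at distance more than $\la^{-M}$ from each point of $\bigcup_ig^i(\mathcal K_i\cap\Z^2)$. For these $a$, the index $j(a)$ satisfies \eqref{EXC} with exponent $M+1$, and $\la_{j(a)}\le3\la$. We get at least $c\la^2/2$ such indices, with $c$ independent of $\delta$. For small $\delta$ this contradicts the definition and Weyl's law.

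At a point of equivalence the two curves have the same invariants $\d_\sigma^j\chi$, up to orientation. By \eqref{CHI} and Lemma \ref{TAME}, these are $O(r^{-(j+1)/2})$ for $j\le17$. Now
\[
\d_\sigma^j\chi=\frac{\ta^{(j+3)}}{\ta''}\Big|\frac{D_1}{D_2}\Big|^{(j+1)/2}+\cdots,
\]
where the omitted terms are polynomials in $y$, $|D_1|^{\pm1/2}$, $|D_2|^{\pm1/2}$ and lower derivatives of $\ta$. Since $|D_1|\asymp r^{1/2}$ and $|D_2|\asymp r^{-1/2}$, induction on $j$ gives the bound.
\end{proof}

\section{Resonances. Proof of Theorem \ref{COLLAR}}

Assume that $\Omega$ has integrable spectrum. We conjugate $K_r$ to an integrable Hamiltonian by a Newton iteration. For $\nu\in\Z^2$, let $\hat f_\nu(y)$ denote the Fourier coefficients of $f$ in $(x,t)$, and put $\langle f\rangle=\hat f_0$.

Absolute constants $k_2<k_3$ will be fixed below. After that we choose a large $A$, and finally we take $r$ small. Put
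\[
Q_0=r^{-A},\qquad Q_{n+1}=Q_n^{51/50},\qquad J_n=[(2-2^{-n})r,\,(4+2^{-n})r].
\]
At stage $n$, the symbol $\lesssim$ allows a factor $C(2^n/r)^C$, with $C$ independent of $n$, $r$ and $A$. Only finitely many such factors occur. For $A$ large and $r$ small, each is at most $Q_n^{1/10}$ for every $n$.

We construct smooth Hamiltonians $\alpha_n(y)+f_n(x,t,y)$ on $\T^2\times J_n$, obtained from $K_r$ by changes of variables, such that $\alpha_0=\alpha_*$, $\alpha_{n+1}=\alpha_n+\langle f_n\rangle$, and
\begin{equation}\label{IND}
\|f_n\|_{k_2}\le Q_n^{-50},\qquad \|\alpha_n\|_{k_3}+\|f_n\|_{k_3}\le Q_n^{300}.
\end{equation}
For $n=0$ this follows from \eqref{KR}. Suppose that it holds up to stage $n$. We drop the index and write
\[
d=Q^{-5},\qquad \varepsilon=d^{10}=Q^{-50}.
\]
Summing the earlier corrections gives $\|\alpha-\alpha_*\|_{k_2}\le r^{200}$. In particular $\alpha''\gtrsim1$ and $\|\alpha\|_{k_2}\lesssim1$.

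\subsection{The resonant coefficients}

The next lemma improves the trivial bound $|\hat f_\nu|\le\varepsilon$ by a factor $d$ at the point of resonance.

\begin{lem}\label{RES}
Let $0<|\nu^0|\le Q$. Suppose that $\nu^0_1\alpha'(y_0)+\nu^0_2=0$ and $[y_0,y_0+3d]\subset J_n$. Then $|\hat f_{\nu^0}(y_0)|\lesssim d^{11}$.
\end{lem}

\begin{proof}
We construct a KAM family at distance about $d$ from $y_0$. Let $m\ge 3$ be an absolute constant, chosen below. Let $y_0+d/2\le y\le y_0+3d$ and $0<|\nu|\le mQ$. If $\nu$ is parallel to $\nu^0$, then $|\nu_1\alpha'(y)+\nu_2|\gtrsim d$. If not, then
\begin{equation}\label{NONRES}
|\nu_1\alpha'(y)+\nu_2|\ge\frac1{2Q},
\end{equation}
because $\alpha'(y_0)$ is rational with denominator at most $Q$, and $Qd=Q^{-4}$.

Say that $F$ has \emph{weight} $j$ if it is a trigonometric polynomial in $(x,t)$ of degree at most $jQ$, and $F$ and its derivatives with respect to $\d_x$, $\d_t$ and $d\cdot\d_y$ are $\lesssim d^{2+8j}$. The truncation $f^Q$ of $f$ to $|\nu|\le Q$ has weight $1$. If $F$ has weight $j\le m$, the equation $\lcal w=F-\langle F\rangle$ has a solution such that $d\cdot w$ has weight $j$. The Poisson bracket of this $w$ with a function of weight $i$ has weight $i+j$. These operations lose finitely many derivatives, and we take $k_2$ large in terms of $m$ and $k_1$ to allow for the loss.

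Solve successively for $w_1,\dots,w_m$ in the Lie series of $w=w_1+\dots+w_m$. The flow of $w$ moves $y$ by $\lesssim d^9$. On $I=[y_0+d,y_0+2d]$, the map $\Psi_w$ brings $\alpha+f$ to
\[
\hat\alpha(y)+F,\qquad \hat\alpha=\alpha+\langle f\rangle+\alpha_{[2]}+\dots+\alpha_{[m]},
\]
where $\alpha_{[j]}(y)$ has weight $j$ and
\[
\|F\|_{k_1}\lesssim d^{-k_1}\big(d^{8m}+Q^{303+k_1-k_3}\big).
\]
The second term accounts for $f-f^Q$. Put $\varkappa=d^{k_1+1}$. We fix $m$, then $k_2\ge 30$, then $k_3\ge400k_2$, so that $\|F\|_{k_1}\le\varkappa^{C_1}$.

The term of weight two is
\[
\alpha_{[2]}=\tfrac12\big\langle\{f^Q,w_1\}\big\rangle
=-\frac12\,\d_y\sum_{0<|\nu|\le Q}\frac{\nu_1|\hat f_\nu(y)|^2}{\nu_1\alpha'(y)+\nu_2}.
\]
For every $\nu$ parallel to $\nu^0$, the factor $\nu_1/(\nu_1\alpha'(y)+\nu_2)$ equals $1/(\alpha'(y)-\alpha'(y_0))$. So these terms cannot cancel. Let
\[
R=\sum_{\nu\parallel\nu^0,\ 0<|\nu|\le Q}|\hat f_\nu(y_0)|^2\le\varepsilon^2=d^{20}.
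\]
Separating the pole at $y_0$, and using \eqref{NONRES} for the other terms, we find
\[
\alpha_{[2]}=\frac{R}{2\alpha''(y_0)(y-y_0)^2}+\mathcal E,\qquad \|\mathcal E\|_{20}\lesssim\varepsilon^2Q^{22}.
\]
Also $\|\langle f\rangle\|_{20}\le d^{10}$, and $\|\alpha_{[j]}\|_{20}\lesssim d^{26-20}$ for $j\ge3$. In particular $\hat\alpha''\ge\varkappa$. The weights give $\|\hat\alpha\|_{k_1}\le\varkappa^{-1}$.

Theorem \ref{KAM} now gives a KAM family $(\Lambda,\ta)$ of $K_r$ with $\Lambda\subset I$. On $\Lambda$,
\begin{equation}\label{POLE}
\Big|\d_y^j\Big(\ta-\alpha-\frac{R}{2\alpha''(y_0)(y-y_0)^2}\Big)\Big|\lesssim d^6,\qquad 0\le j\le20 .
\end{equation}
The derivatives of the pole term of order at most $12$ are $\lesssim d^{20-14}$. So the family is admissible. At the point given by Proposition \ref{JETS}, the case $j=20$ of \eqref{POLE} gives $R\,d^{-22}\lesssim1$. Since $|\hat f_{\nu^0}(y_0)|^2\le R$, the lemma follows.
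\end{proof}

\subsection{The Newton step}

Choose intervals $J_{n+1}\subset J''\subset J'\subset J_n$ with equal margins. Call $\nu\neq0$ \emph{resonant} if $\nu_1\alpha'+\nu_2$ vanishes at a point $y_\nu\in J'$. Put
\[
f^{\rm res}(x,t)=\sum_{\nu\ \rm resonant}\hat f_\nu(y_\nu)\,e^{2\pi i(\nu_1x+\nu_2t)}.
\]
Using Lemma \ref{RES} for $|\nu|\le Q$ and \eqref{IND} for $|\nu|>Q$, we get
\begin{equation}\label{FRES}
\|f^{\rm res}\|_0\lesssim Q^2d^{11}+Q^{302-k_3}\lesssim Q^{-53}.
\end{equation}

The equation
\[
\lcal u=f-\langle f\rangle-f^{\rm res}
\]
has no small divisors on $J''$. If $\nu$ is resonant, then
\[
\hat u_\nu(y)=\frac{\hat f_\nu(y)-\hat f_\nu(y_\nu)}{2\pi i\,\nu_1\,(\alpha'(y)-\alpha'(y_\nu))}.
\]
This is a quotient of two divided differences, and the one in the denominator is $\gtrsim1$. If $\nu$ is not resonant and $\nu_1\ne0$, then $|\alpha'+\nu_2/\nu_1|\gtrsim1$ on $J''$. If $\nu_1=0$, the divisor is a non-zero integer. We lose one derivative in the division and three in summing over $\nu$. The product and interpolation inequalities give
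\[
\|u\|_j\lesssim\|f\|_{j+4}+\|\alpha\|_{j+2}\|f\|_4,\qquad j\le k_3-4 .
\]
Let $w$ be obtained from $u$ by a standard smoothing operator at frequency $Q$ in all three variables. Then
\[
\|w\|_3\lesssim\varepsilon,\qquad \|w\|_{k_3+1}\lesssim Q^{305},\qquad \|u-w\|_1\lesssim Q^{305-k_3}.
\]
The map $\Psi_w$ sends $\T^2\times J_{n+1}$ into $\T^2\times J''$. It brings $\alpha+f$ to $\alpha_{n+1}+f_{n+1}$, where, by Taylor's formula,
\[
\|f_{n+1}-f^{\rm res}-\lcal(u-w)\|_0\lesssim\varepsilon^2 .
\]
By \eqref{FRES}, $\|f_{n+1}\|_0\lesssim Q^{-53}$. The usual estimates for flows and compositions, which are linear in the highest norm, give
\[
\|\alpha_{n+1}\|_{k_3}+\|f_{n+1}\|_{k_3}\lesssim Q^{305}.
\]
Since $k_3\ge400k_2$, interpolation gives $\|f_{n+1}\|_{k_2}\lesssim Q^{-52}$. As $Q_{n+1}^{-50}=Q^{-51}$ and $Q_{n+1}^{300}=Q^{306}$, this proves \eqref{IND} at stage $n+1$.

\subsection{The foliation}

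The $n$th change of variables is within $Q_n^{-49}$ of the identity in $C^2$. Hence the compositions converge in $C^1$. Moreover $f_n\to0$ and $\alpha_n\to\alpha_\infty$ in $C^{k_2}$, with $\alpha_\infty''>0$. At $t=0$ we obtain an embedding of $\T\times[2r,4r]$, within $r^2$ of the identity in $C^1$, which conjugates
\[
(x,y)\mapsto(x+\alpha_\infty'(y),y)
\]
to $T$. On its image, every point has a rotation number $\omega(x,y)\asymp\sqrt y$. The function $\omega$ is continuous there and strictly increasing in $y$.

This holds for every small $r$, and the rotation number does not depend on the conjugacy. So $\omega$ is a continuous invariant function on a collar $\T\times(0,y_1)$. It is strictly increasing in $y$ and tends to $0$ uniformly as $y\to0$. For small $\omega_0$ the set $U=\{\omega<\omega_0\}$ is $T$-invariant and contains a smaller collar. The map $(x,y)\mapsto(x,\omega)$ is a homeomorphism of $U$ onto $\T\times(0,\omega_0)$, and the level sets of $\omega$ are essential invariant curves. This proves Theorem \ref{COLLAR}. \qed

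\section{Proof of Theorem \ref{MAIN} and Corollary \ref{HEAR}}

An ellipse has integrable spectrum by Lemma \ref{ELL}. Conversely, if $\Omega$ has integrable spectrum, the annulus $U$ constructed above satisfies the hypotheses of Theorem \ref{BIRK}. So $\Omega$ is an ellipse. This proves Theorem \ref{MAIN}.

Under the first hypothesis of Corollary \ref{HEAR}, use for $\Omega$ the rules of $E$. By Weyl's law, a set of eigenvalues of $E$ of upper density at most $\delta$ accounts for a set of eigenvalues of $\Omega$ of upper density at most $\delta|E|/|\Omega|$. Hence the spectrum of $\Omega$ is integrable, and $\Omega$ is an ellipse. If the two spectra are equal, the heat trace shows that $\Omega$ and $E$ have the same area and perimeter. Among ellipses of given area the perimeter increases strictly with the eccentricity, so $\Omega$ and $E$ are congruent. \qed

\end{document}
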